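\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{ha}{Harmonic Analysis Result}
\newtheorem{ep}{Euler Product Result}
\newtheorem{nt}{Number Theory Result}
\newtheorem{probres}{Probability Result}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\tn}[1]{\left|\!\left|\!\left|#1\right|\!\right|\!\right|}

\title[Arbitrarily weighted random multiplicative functions]{Almost sure bounds for arbitrarily weighted Steinhaus random multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a Steinhaus random multiplicative function. We show that for every bounded sequence $(a_n)$, the sum $\sum_{n\le x}a_nf(n)$ is almost surely at most $\sqrt x(\log x)^{\sqrt2-1+o(1)}$ in modulus, and we exhibit a set of integers whose indicator attains this exponent. We then pass from the model to Dirichlet polynomials and character sums. For all bounded coefficients and all real $q>1$, we prove the sharp bound $x^q(\log x)^{(q-1)^2}$ for their $2q$-th moments, once the height or modulus exceeds $x^{\lceil q\rceil+\varepsilon}$.
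\end{abstract}

\maketitle

\section{Introduction}

Attach to the primes independent random variables $f(p)$, each uniform on the unit circle, and extend $f$ by the rule $f(mn)=f(m)f(n)$. The result is a \emph{Steinhaus random multiplicative function}. It is the usual model for $n^{-it}$ at a random height $t$, and for a random Dirichlet character. A Dirichlet polynomial with coefficients $a_n$ is accordingly modelled by
\[ S_a(x)\coloneqq\sum_{n\le x}a_nf(n). \]

The almost sure size of $S_a(x)$ is known for a few special weights. The weight $a_n=n^{-1/2}$ was studied by Aymone, Heap and Zhao \cite{AHZ} as a model for the zeta function on the critical line. Hardy \cite{Hardy} proved that its largest fluctuations have size $\exp((1+o(1))\sqrt{\log_2x\log_4x})$, where $\log_k$ is the logarithm iterated $k$ times. For $a_n=1$ the answer is $\sqrt x(\log_2x)^{1/4+o(1)}$. Here the lower bound is due to Harper \cite{HarperFluct}, and the upper bound to Durkan and Pearce-Crump \cite{DPC} and Verreault \cite{Verreault}, following Lau, Tenenbaum and Wu \cite{LTW} and Caich \cite{Caich}. All of these proofs go through the random Euler product
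\[ F_y(s)\coloneqq\prod_{p\le y}\bigl(1-f(p)p^{-s}\bigr)^{-1}. \]
At the other extreme are sets with very few multiplicative relations, such as the values of a suitable polynomial. There the fluctuations have the order given by the classical law of the iterated logarithm \cite{KSX,Shala}.

This leaves the general question: how large can the fluctuations be for a bounded weight? If the $f(n)$ were independent, the answer would be $\sqrt{x\log_2x}$, and the results above might suggest that multiplicativity never makes matters worse. On the other hand, a general weight has no Euler product, and second or fourth moments only give $\sqrt x(\log x)^{1/2+o(1)}$. We know of no better general bound in the literature. The truth lies strictly between these two.

\begin{theorem}[Upper Bound]\label{T:1}
Let $(a_n)$ be any fixed sequence of complex numbers with $|a_n|\le1$, and let $\varepsilon>0$. Then almost surely, as $x\to\infty$,
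\[ S_a(x)\ll\sqrt x\,(\log x)^{\sqrt2-1}(\log_2x)^{\sqrt2/4+\varepsilon}. \]
\end{theorem}

\begin{theorem}[Lower Bound]\label{T:2}
Let $\mathcal A$ be the set of positive integers $n$ for which $\lfloor(\log n)^2\rfloor$ is even, and let $\varepsilon>0$. Then almost surely
\[ \limsup_{x\to\infty}\frac{\bigl|\sum_{n\le x,\ n\in\mathcal A}f(n)\bigr|}{\sqrt x\,(\log x)^{\sqrt2-1-\varepsilon}}=\infty. \]
\end{theorem}

So the extremal exponent of $\log x$ is $\sqrt2-1=0.414\ldots$. We do not determine the extremal power of $\log_2x$.

The purpose of the model is to predict the behaviour of Dirichlet polynomials, and our other two results confirm its predictions. Harper \cite{HarperHigh} proved that for fixed real $q\ge1$,
\begin{equation}\label{eq:harper}
\E\Bigl|\sum_{n\le x}f(n)\Bigr|^{2q}\asymp_q x^q(\log x)^{(q-1)^2}.
\end{equation}
We show that the upper bound survives both the insertion of arbitrary bounded coefficients and the replacement of $f(n)$ by $n^{-it}$ or $\chi(n)$.

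\begin{theorem}[Real Moments]\label{T:3}
Let $q>1$ be real, $\varepsilon>0$, $x\ge2$ and $|a_n|\le1$. If $T\ge x^{\lceil q\rceil+\varepsilon}$, then
\[ \frac1T\int_T^{2T}\max_{u\le x}\Bigl|\sum_{n\le u}a_nn^{-it}\Bigr|^{2q}\,dt\ll_{q,\varepsilon}x^q(\log x)^{(q-1)^2}. \]
Similarly, for every modulus $r\ge x^{\lceil q\rceil+\varepsilon}$,
\[ \frac1{\varphi(r)}\sum_{\chi\bmod r}\Bigl|\sum_{n\le x}a_n\chi(n)\Bigr|^{2q}\ll_{q,\varepsilon}x^q(\log x)^{(q-1)^2}. \]
\end{theorem}

Taking $a_n=f(n)$ and averaging with \eqref{eq:harper} shows that these bounds are best possible, the second already for prime $r$. For integer $q$ they follow by expanding the power and replacing $a_n$ by $1$. No such argument is available for other $q$, and for $1<q<2$ H\"older's inequality gives the exponent $q-1$ in place of $(q-1)^2$. In terms of large values, Theorem \ref{T:3} with $q=1+\alpha$ says that the polynomial exceeds $\sqrt x(\log x)^\alpha$ for a proportion $\ll(\log x)^{-2\alpha-\alpha^2}$ of heights. The mean value theorem gives $(\log x)^{-2\alpha}$.

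\begin{theorem}[Typical Heights]\label{T:4}
Let $|a_n|\le1$, $0<\varepsilon<1/2$ and $\lambda\ge1$. For all $t\in[T,2T]$ outside a set of measure $O_\varepsilon(T\lambda^{-2\sqrt2})$, we have
\[ \Bigl|\sum_{n\le x}a_nn^{-it}\Bigr|\le\lambda\sqrt x\,(\log x)^{\sqrt2-1}(\log_2x)^{\sqrt2/4+\varepsilon}\qquad\text{for all }16\le x\le T^{1/2-\varepsilon}. \]
If $a_n=\mathbf 1_{\mathcal A}(n)$ and $\sqrt2-1$ is replaced by any smaller number, then for each fixed $\lambda$ the set of $t$ with this property has measure $o(T)$.
\end{theorem}

The earlier sharp bounds for non-integer high moments that we know of concern multiplicative coefficients. Szab\'o \cite{Szabo} treated unweighted character sums with $q>2$ under the generalised Riemann hypothesis, and Dong, Wang, Zhang and Zhao \cite{DWZZ} give conditional bounds with multiplicative weights. The closest work is the recent preprint \cite{TwoFour} on $1\le q\le2$. It covers unweighted sums in a longer range of $x$ than ours, considers multiplicative weights, and also uses complex interpolation. In a related direction, Chen et al.\ \cite{Chen} compare Steinhaus norms with norms on a unit interval of the critical line. Montgomery's mean value conjecture \cite[Chapter 7]{Ten} predicts the bound $x^{q+o(1)}$ already for $T\ge x^q$. Our method says nothing in that longer range.

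\subsection{Outline of the proof of Theorem \ref{T:1}}
We prove the upper bound of \eqref{eq:harper} for $S_a(x)$, and apply the Borel--Cantelli lemma at the points $e^j$. The $2q$-th moment leads to the exponent $((q-1)^2+1)/2q$, which is least at $q=\sqrt2$.

To estimate the moment, we reveal the $f(p)$ in blocks $\sqrt y<p\le y$ and follow the conditional mean square of $S_a(x)$. A Poincar\'e inequality bounds the effect of one block by the operator norm of a matrix, essentially
\[ \Bigl(\sum_{l\ y\text{-smooth}}a_{plm}f(l)\Bigr)_{p,m}, \]
where $p$ runs over the block and $m$ over integers with no prime factor up to $y$. This matrix takes over the role of the Euler product. When $a_n=1$ its entries depend only on $pm$, and its singular values behave like rescaled values of $|F_y(1/2+it)|$. This suggests bounding the sum of the $2q$-th powers of the singular values. We do so for all weights by a matrix version of Weissler's inequality \cite{Weissler}, with the same constant as for scalars.

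\subsection{Outline of the proof of Theorem \ref{T:2}}
Near $n=e^v$, the indicator of $\mathcal A$ correlates with $n^{-2\pi iv}$. As $v$ ranges up to $\log x$, the sum over $\mathcal A$ therefore samples the Euler product on an interval of length about $\log x$. On such an interval the Euler product reaches $(\log x)^{\sqrt2-o(1)}$. This is the case $\theta=1$ of the exponent $\sqrt{1+\theta}$ of Arguin, Ouimet and Radziwi\l\l\ \cite{AOR}, studied for the random model in \cite{ADH}. A peak has width about $1/\log x$, which accounts for the exponent $\sqrt2-1$. To pass from the peak to the sum we condition on all but the largest primes, as in \cite{HarperFluct}.

\subsection{Outline of the proofs of Theorems \ref{T:3} and \ref{T:4}}
Let $k=\lceil q\rceil$. On short polynomials, the substitution $f(n)\mapsto n^{-it}$ is bounded in $L^2$ and in $L^{2k}$. One cannot interpolate on this subspace directly. We therefore construct an operator, bounded on all of $L^2$ and $L^{2k}$ independently of the number of primes, whose range consists of short polynomials. It is a substitute for the de la Vall\'ee Poussin kernel, and comes from the analyticity of the Poisson semigroup. The use of analytic semigroups to control low degree projections goes back to Pisier \cite{PisierK}. Our division of the primes into blocks, with a limit on the number of prime factors in each, is in the style of \cite{HarperZeta,HRS}.

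\medskip
Throughout, $p$ is a prime, $P(n)$ is the largest prime factor of $n$ (with $P(1)=1$), and $\Omega(n)$ counts prime factors with multiplicity. An integer is \emph{$y$-smooth} if all its prime factors are at most $y$, and \emph{$y$-rough} if they all exceed $y$. We let $\mathcal F_y$ be the $\sigma$-algebra generated by the $f(p)$ with $p\le y$, and write $\|X\|_s=(\E|X|^s)^{1/s}$. Implied constants may depend on the fixed parameters $q$, $k$, $\varepsilon$ and $B$. Except in almost sure statements, they do not depend on the weights.

\section{Upper bound}

Fix a real number $q>1$, and put
\[ k=\lceil q\rceil,\qquad \beta=\frac{(q-1)^2}{2q}=\frac q2+\frac1{2q}-1. \]

\subsection{A moment inequality for matrices}
The Schatten norm $\|A\|_{S^s}$ of a finite matrix is the $\ell^s$ norm of its singular values. Thus $S^2$ gives the Hilbert--Schmidt norm and $S^\infty$ the operator norm. For a random matrix $X$ we write
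\[ \tn X=\bigl(\E\|X\|_{S^{2q}}^{2q}\bigr)^{1/2q}. \]
The next lemma is a complex counterpart of an inequality of Ball, Carlen and Lieb \cite{BCL} for random signs, from which Ben-Aroya, Regev and de Wolf \cite{BRW} deduced hypercontractivity for matrices. The constant there is $2q-1$. We need the constant $q$, because it becomes an exponent of $\log x$.

\begin{lemma}\label{L:disc}
Let $G$ be a polynomial with matrix coefficients, and let $z$ be uniform on the unit circle. Then
\[ \tn{G(z)}^2\le\|G(0)\|_{S^{2q}}^2+q\tn{G'(z)}^2. \]
\end{lemma}

\begin{proof}
By adding zero rows or columns we may assume that the matrices are square. Let $\Phi(A)=\|A\|_{S^{2q}}^{2q}$. We first show that
\begin{equation}\label{eq:laplace}
\Delta_w\Phi(A+wD)\big|_{w=0}\le4q^2\|A\|_{S^{2q}}^{2q-2}\|D\|_{S^{2q}}^2,
\end{equation}
where $\Delta_w$ is the Laplacian in the complex variable $w$.

By unitary invariance we may take $A$ diagonal, with entries $\sigma_i\ge0$. We have $\Phi(A)=\frac12\operatorname{tr}h(\tilde A)$, where $h(u)=|u|^{2q}$ and $\tilde A=\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$. Since $h$ is $C^2$, so is $\Phi$. By the Daleckii--Krein formula \cite[Theorem V.3.3]{Bhatia}, its second derivative in the direction $D$ is
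\[ \frac12\sum_{a,b}\frac{h'(\mu_a)-h'(\mu_b)}{\mu_a-\mu_b}|\tilde D_{ab}|^2. \]
Here the $\mu_a$ are the eigenvalues of $\tilde A$, the entries of $\tilde D$ are taken in an eigenbasis, and quotients are read as limits where necessary. The eigenvalues are $\pm\sigma_i$, with eigenvectors $(e_i,\pm e_i)/\sqrt2$, and the entries of $\tilde D$ are $\frac12(\pm D_{ij}\pm\overline{D_{ji}})$. When we add the second derivatives in the directions $D$ and $iD$, the cross terms cancel. Summing over the four choices of sign, we find that the left side of \eqref{eq:laplace} equals
\[ 4q\sum_{i,j}\frac{\sigma_i^{2q}-\sigma_j^{2q}}{\sigma_i^2-\sigma_j^2}|D_{ij}|^2. \]
This vanishes if $A=0$, so by homogeneity we may suppose that $\sum_i\sigma_i^{2q}=1$. Put $\omega_{ij}=(\sigma_i^{2q}+\sigma_j^{2q})/2$. By H\"older's inequality and convexity,
\[ \frac{\sigma_i^{2q}-\sigma_j^{2q}}{\sigma_i^2-\sigma_j^2}=q\int_0^1\bigl(u\sigma_i^2+(1-u)\sigma_j^2\bigr)^{q-1}du\le q\,\omega_{ij}^{1-1/q}. \]
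Every row and column of $D$ has length at most $\|D\|_{S^\infty}$, so
\[ \sum_{i,j}|D_{ij}|^2=\|D\|_{S^2}^2,\qquad\sum_{i,j}\omega_{ij}|D_{ij}|^2\le\|D\|_{S^\infty}^2. \]
Complex interpolation between these two bounds, with parameter $1-1/q$, gives $\sum_{i,j}\omega_{ij}^{1-1/q}|D_{ij}|^2\le\|D\|_{S^{2q}}^2$. This proves \eqref{eq:laplace}.

Now suppose that $G\ne0$, and put $U(s)=\E\Phi(G(\sqrt s\,z))$ and $b=\tn{G'(z)}^2$. The functions $\Phi\circ G$ and $\Phi\circ G'$ are subharmonic, so their circular means increase with the radius. As $G$ is harmonic, the Laplacian of $\Phi\circ G$ at a point $w$ is the left side of \eqref{eq:laplace} with $A=G(w)$ and $D=G'(w)$. Averaging over a circle and using H\"older's inequality, we obtain
\[ (sU'(s))'\le q^2b\,U(s)^{1-1/q}\qquad(0<s\le1). \]
Since $U$ is increasing, integration gives $U'\le q^2b\,U^{1-1/q}$. Hence $(U^{1/q})'\le qb$, and a second integration completes the proof.
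\end{proof}

\begin{lemma}\label{L:matrix}
Let $h$ be completely multiplicative, with $0\le h(p)<1$. Let $A_l$ be matrices of a common size, indexed by the $y$-smooth integers, with only finitely many nonzero. If $\|A_l\|_{S^{2q}}\le h(l)$ for all $l$, then
\[ \tn{\sum_lA_lf(l)}^2\le\prod_{p\le y}\Bigl(1+\frac{q\,h(p)^2}{(1-h(p))^4}\Bigr). \]
\end{lemma}

\begin{proof}
We use induction on the number of primes. Let $p$ be the largest one, let $\Pi$ be the product over the others, and write the sum as $\sum_{\nu\ge0}X_\nu f(p)^\nu$, with the $X_\nu$ independent of $f(p)$. By the inductive hypothesis, $\tn{X_\nu}\le h(p)^\nu\Pi^{1/2}$. Apply Lemma \ref{L:disc} to the variable $f(p)$, and then Minkowski's inequality in the other variables. This bounds the left side by
\[ \tn{X_0}^2+q\Bigl(\sum_{\nu\ge1}\nu\tn{X_\nu}\Bigr)^2\le\Pi\Bigl(1+\frac{q\,h(p)^2}{(1-h(p))^4}\Bigr).\qedhere \]
\end{proof}

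\subsection{Bounding the conditional mean square}
We shall use two standard results.

\begin{probres}[Maurey and Pisier, see {\cite[Theorem 2.2]{Pisier}}]\label{PR:poincare}
Let $G$ be a real Lipschitz function of finitely many independent angles, each uniform on $[0,2\pi]$. For $s\ge1$ we have
\[ \|G-\E G\|_s\ll_s\bigl\|\,|\nabla G|\,\bigr\|_s. \]
If $|\nabla G|\le L$ almost everywhere, then $\p(|G-\E G|\ge u)\le2e^{-cu^2/L^2}$ for $u\ge0$, with $c>0$ absolute. No constant depends on the number of angles.
\end{probres}

The cited theorem concerns Gaussian variables. The version above follows by writing each angle as $2\pi$ times the normal distribution function of a Gaussian, which is a Lipschitz change of variable.

\begin{nt}[{\cite[Theorem 2.14]{MV}}]\label{NT:mean}
Let $h\ge0$ be multiplicative. Suppose that $\sum_{p\le u}h(p)\log p\le Au$ for all $u\ge1$, and that $\sum_p\sum_{\nu\ge2}h(p^\nu)p^{-\nu}\log p^\nu\le A$. Then for $u\ge2$,
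\[ \sum_{n\le u}h(n)\ll_A\frac u{\log u}\sum_{n\le u}\frac{h(n)}n. \]
\end{nt}

Put $y_0=1$ and $y_j=\exp(2^j)$ for $j\ge1$, and let $\mathcal P_j$ be the set of primes in $(y_{j-1},y_j]$. For a finitely supported sequence $(a_n)$, define
\[ V_j=\Biggl(\sum_{m\ y_j\text{-rough}}\Bigl|\sum_{l\ y_j\text{-smooth}}a_{lm}f(l)\Bigr|^2\Biggr)^{1/2}. \]
Thus $V_j^2$ is the expectation of $|\sum_na_nf(n)|^2$ given $\mathcal F_{y_j}$. We need to allow slightly unbounded weights. For $x\ge2$ and a completely multiplicative function $g\ge1$, write
\[ \Gamma=\Gamma(g)=\exp\Bigl(\sum_{p\le x}\frac{g(p)^2-1}p\Bigr). \]

\begin{lemma}\label{L:square}
Let $g$ be completely multiplicative, with $1\le g(p)\le\min(B,p^{1/5})$, and let $y_J<x$. Suppose that $|a_n|\le g(n)$, and that $a_n=0$ unless $n\le x$ and $P(n)>y_J$. Then for $J\ge1$,
\[ \|V_J\|_{2q}\ll\Gamma^q\sqrt x\,(\log y_J)^\beta. \]
\end{lemma}

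\begin{proof}
Fix $1\le j\le J$ and write $y=y_j$. In this proof $p$ runs over $\mathcal P_j$ unless another range is shown, $l$ runs over $y$-smooth integers, and $m$ over $y$-rough integers with $1<m\le x$. The value $m=1$ may be omitted, because $a_n$ vanishes on $y$-smooth integers.

Write $f(p)=e^{i\theta_p}$. The quantity $V_j$ is the length of the vector with coordinates $v_m=\sum_la_{lm}f(l)$. Its gradient with respect to $(\theta_p)_{p\in\mathcal P_j}$ therefore has length at most $\|H\|_{S^\infty}$, where $H=(\partial v_m/\partial\theta_p)_{p,m}$. Also, $\E(V_j\mid\mathcal F_{y_{j-1}})\le V_{j-1}$ by Cauchy--Schwarz. Applying Probability Result \ref{PR:poincare} conditionally on $\mathcal F_{y_{j-1}}$, we obtain
\begin{equation}\label{eq:step}
\|V_j\|_{2q}\le\|V_{j-1}\|_{2q}+O(\tn H).
\end{equation}
The exponent of $p$ in an integer is the number of $\nu\ge1$ for which $p^\nu$ divides it. Hence
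\[ \frac{\partial v_m}{\partial\theta_p}=i\sum_{\nu\ge1}f(p)^\nu\sum_la_{p^\nu lm}f(l). \]
Multiplying rows by numbers of modulus one does not change singular values, so
\begin{equation}\label{eq:H}
\tn H\le\sum_{\nu\ge1}\tn{\sum_lA_{\nu,l}f(l)},\qquad\text{where }A_{\nu,l}=(a_{p^\nu lm})_{p,m}.
\end{equation}

The matrices $A_{\nu,l}$ are deterministic. We claim that
\begin{equation}\label{eq:A}
\|A_{\nu,l}\|_{S^{2q}}\ll2^{-\nu/4}\,\sqrt{\Gamma x}\,(\log y)^{\frac1{2q}-1}\,\frac{g(l)}{\sqrt l}.
\end{equation}
By Number Theory Result \ref{NT:mean} and the estimates of Mertens and Chebyshev, for $u\le x$ we have
\begin{equation}\label{eq:sieve}
\sum_{m\le u}g(m)^2\ll\frac{\Gamma u}{\log y},\qquad\sum_{\substack{p\le u\\p\in\mathcal P_j}}g(p)^2\ll\frac u{\log y}.
\end{equation}
Put $X=x/l$. The entries of $A_{\nu,l}$ have modulus at most $g(l)g(p)^\nu g(m)\mathbf 1_{p^\nu m\le X}$, and so
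\begin{equation}\label{eq:HS}
\|A_{\nu,l}\|_{S^2}^2\ll\frac{g(l)^2\,\Gamma X}{\log y}\sum_p\frac{g(p)^{2\nu}}{p^\nu}.
\end{equation}
For $\nu\ge2$ the last sum is at most $\sum_pp^{-3\nu/5}\ll2^{-3\nu/5}y_{j-1}^{-1/5}$, and \eqref{eq:A} follows because the $S^{2q}$ norm is at most the $S^2$ norm. For $\nu=1$ the sum is $O(1)$, and we also need the operator norm. Partial summation in \eqref{eq:sieve} gives
\[ \sum_{m\le X/p}\frac{g(m)^2}{\sqrt m}\ll\frac{\Gamma\sqrt{X/p}}{\log y},\qquad\sum_{\substack{p\le X/m\\p\in\mathcal P_j}}\frac{g(p)^2}{\sqrt p}\ll\frac{\sqrt{X/m}}{\log y}. \]
Schur's test, with the test vectors $g(p)/\sqrt p$ and $g(m)/\sqrt m$, now shows that
\[ \|A_{1,l}\|_{S^\infty}\ll\frac{g(l)\sqrt{\Gamma X}}{\log y}. \]
Together with \eqref{eq:HS} and the inequality $\|A\|_{S^{2q}}\le\|A\|_{S^2}^{1/q}\|A\|_{S^\infty}^{1-1/q}$, this proves \eqref{eq:A}.

We apply Lemma \ref{L:matrix} with $h(l)=g(l)/\sqrt l$. The product in that lemma is $\ll(\Gamma\log y)^q$, so \eqref{eq:H} and \eqref{eq:A} give
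\[ \tn H\ll\Gamma^{(q+1)/2}\sqrt x\,(\log y)^{\frac q2+\frac1{2q}-1}\le\Gamma^q\sqrt x\,2^{j\beta}. \]
Finally, $V_0^2=\sum_n|a_n|^2\ll\Gamma x$ by Number Theory Result \ref{NT:mean}. Since $\beta>0$, summing \eqref{eq:step} over $j\le J$ proves the lemma.
\end{proof}

\subsection{Moments of the weighted sum}
We recall the even moment inequality \cite[Lemma 9]{AHZ}. As the $k$-fold divisor function is at most $k^{\Omega(n)}$, it shows that for any finite sum,
\begin{equation}\label{eq:even}
\Bigl\|\sum_nc_nf(n)\Bigr\|_{2k}^2\le\sum_nk^{\Omega(n)}|c_n|^2.
\end{equation}

\begin{proposition}\label{P:moment}
Let $g$ be completely multiplicative, with $1\le g(p)\le\min(B,p^{1/10})$. If $|a_n|\le g(n)$ and $x\ge2$, then
\[ \|S_a(x)\|_{2q}\ll\Gamma^q\sqrt x\,(\log x)^\beta. \]
\end{proposition}

\begin{proof}
Fix $J_0\ge1$ with $y_{J_0}\ge k^5$. There are $(\log2x)^{O(1)}$ terms with $P(n)\le y_{J_0}$. Each has modulus at most $x^{1/10}$, so together they contribute $O(\sqrt x)$.

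For $J\ge J_0$ with $y_J<x$, let $S_J$ be the sum of the terms with $P(n)\in\mathcal P_{J+1}$. Let $\gamma$ be the completely multiplicative function equal to $\sqrt k$ on $\mathcal P_{J+1}$ and to $1$ at the other primes. Condition on $\mathcal F_{y_J}$, and apply H\"older's inequality and \eqref{eq:even}. This gives $\|S_J\|_{2q}\le\|V_J\|_{2q}$, where $V_J$ is formed with the coefficients
\[ a_n\gamma(n)\mathbf 1_{n\le x,\ P(n)\in\mathcal P_{J+1}}. \]
We have $g(p)\gamma(p)\le\min(B\sqrt k,p^{1/5})$ and $\Gamma(g\gamma)\ll\Gamma(g)$. Lemma \ref{L:square} therefore gives $\|S_J\|_{2q}\ll\Gamma^q\sqrt x\,2^{J\beta}$, and it remains to sum over $2^J<\log x$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{T:1}}
We control all partial sums at once by the following theorem.

\begin{ha}[Carleson--Hunt, see {\cite[Chapter 6]{Grafakos}}]\label{HA:CH}
Let $1<s<\infty$, and let $G(t)=\int_\R\widehat G(\xi)e^{i\xi t}d\xi$ be a Schwartz function. Then, with the supremum taken over intervals $I$,
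\[ \int_\R\sup_I\Bigl|\int_I\widehat G(\xi)e^{i\xi t}d\xi\Bigr|^sdt\ll_s\int_\R|G(t)|^s\,dt. \]
\end{ha}

Fix a Schwartz function $\phi$ with $\widehat\phi$ supported in $[-1/4,1/4]$ and $|\phi|\ge1$ on $[1,2]$. For $T\ge x$, the functions $n^{-it}\phi(t/T)$ with $n\le x$ have their spectra in disjoint intervals. Hence for any coefficients $c_n$,
\begin{equation}\label{eq:maximal}
\int_T^{2T}\max_{u\le x}\Bigl|\sum_{n\le u}c_nn^{-it}\Bigr|^{2q}dt\ll\int_\R\Bigl|\sum_{n\le x}c_nn^{-it}\Bigr|^{2q}|\phi(t/T)|^{2q}\,dt.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:1}]
Put $c_n=a_nf(n)$ in \eqref{eq:maximal} and take expectations. For each $t$ the function $f(n)n^{-it}$ has the same law as $f$. Proposition \ref{P:moment}, with $g=1$, therefore gives
\[ \E\max_{u\le x}|S_a(u)|^{2q}\ll x^q(\log x)^{(q-1)^2}. \]
Choose $q=\sqrt2$, so that $(q-1)^2-2q(\sqrt2-1)=-1$. By Markov's inequality, for $j\ge3$,
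\begin{equation}\label{eq:BC}
\p\Bigl(\max_{u\le e^j}|S_a(u)|>\lambda e^{j/2}j^{\sqrt2-1}(\log j)^{\sqrt2/4+\varepsilon}\Bigr)\ll\frac{\lambda^{-2\sqrt2}}{j(\log j)^{1+2\sqrt2\varepsilon}}.
\end{equation}
The right side is summable in $j$, and the theorem follows from the first Borel--Cantelli lemma.
\end{proof}

\section{Lower bound}

Fix $\varepsilon>0$, and let $N$ be an integer tending to infinity. Put
\[ Y=e^{3N/5},\qquad\sigma=\frac{(\log N)^2}N,\qquad\mathcal V=\Bigl\{v\in\tfrac1N\mathbb Z:N\le v\le\tfrac{11}{10}N\Bigr\}, \]
so that $|\mathcal V|\asymp N^2$. For $v\in\mathcal V$, write $s_v=1/2+\sigma+2\pi iv$.

\subsection{A large value of the Euler product}

\begin{ep}\label{EP}
For fixed $b>0$, and uniformly for $v,w\in\mathcal V$,
\begin{gather*}
\E|F_Y(s_v)|^{2b}\asymp_b\sigma^{-b^2},\\
\E|F_Y(s_v)F_Y(s_w)|^{2b}\asymp_b\sigma^{-2b^2}\bigl|\zeta(1+2\sigma+2\pi i(v-w))\bigr|^{2b^2}.
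\end{gather*}
\end{ep}

\begin{proof}
By the binomial series and Parseval's identity, the factor at $p$ in the second expectation is
\[ 1+b^2|p^{-s_v}+p^{-s_w}|^2+O_b(p^{-2})=1+\frac{2b^2\bigl(1+\cos(2\pi(v-w)\log p)\bigr)}{p^{1+2\sigma}}+O_b(p^{-2}), \]
and it is at least $1$. In the first expectation the factor is $1+b^2p^{-1-2\sigma}+O_b(p^{-2})$. Since $\sum_{p>Y}p^{-1-2\sigma}=o(1)$, both claims follow from the Euler product for $\zeta$.
\end{proof}

\begin{lemma}\label{L:peak}
With probability $1-o(1)$, we have $\max_{v\in\mathcal V}|F_Y(s_v)|\ge N^{\sqrt2-\varepsilon}$.
\end{lemma}

\begin{proof}
Let $Z$ be the number of $v\in\mathcal V$ with $|F_Y(s_v)|>N^{\sqrt2}$. Take a small $\eta>0$ and put $b=\sqrt2+\eta$, so that $\E|F_Y(s_v)|^{2b}=N^{b^2+o(1)}$. Comparison with the moments of orders $2(b\pm\eta)$ shows that values of $|F_Y(s_v)|$ outside $(N^{b-\eta},N^{b+\eta})$ contribute at most $N^{b^2-\eta^2+o(1)}$ to this expectation. Hence
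\[ \p\bigl(|F_Y(s_v)|>N^{\sqrt2}\bigr)\ge N^{b^2-2b(b+\eta)-o(1)}. \]
As $\eta$ is arbitrary, this probability is at least $N^{-2-o(1)}$, and so $\E Z\ge N^{-o(1)}$.

We bound the probability that both $v$ and $w$ are counted by Markov's inequality and Euler Product Result \ref{EP}. If $|v-w|\ge1$, the value of $\zeta$ is $O(\log N)$, and the choice $b=\sqrt2$ gives the bound $N^{-4+o(1)}$. If $|v-w|=j/N<1$, the value of $\zeta$ is $O(N/(j+1))$, and the choice $b=1/\sqrt2$ gives $O(N^{-2}/(j+1))$. Summing over pairs, we obtain $\E Z^2\le N^{o(1)}$. By Cauchy--Schwarz, $\p(Z>0)\ge N^{-o(1)}$.

Now regard $G=\max_v\log|F_Y(s_v)|$ as a function of the arguments of the $f(p)$. It satisfies
\[ |\nabla G|^2\le\sum_{p\le Y}(\sqrt p-1)^{-2}\ll\log N. \]
By Probability Result \ref{PR:poincare}, there is an absolute $c>0$ such that $\p(|G-\E G|\ge\eta\log N)\le2N^{-c\eta^2}$. Since $G>\sqrt2\log N$ with probability at least $N^{-o(1)}$, we must have $\E G\ge(\sqrt2-o(1))\log N$. A second use of the same inequality proves the lemma.
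\end{proof}

\subsection{From the Euler product to the conditional variance}
Let $\delta\in(0,1)$ be a small absolute constant, chosen below. Let $E_v$ be the set of real $u\in(e^v,e^{v+\delta}]$ for which $\lfloor(\log u)^2\rfloor$ is even. It is a union of $O(N)$ intervals. Since $e^{v+\delta}<Y^2$, we can write
\begin{equation}\label{eq:linear}
\Sigma_v\coloneqq\sum_{n\in E_v}f(n)=C_v+\sum_{p>Y}f(p)C_{v,p},\qquad C_{v,p}=\sum_{l:\ lp\in E_v}f(l),
\end{equation}
where $C_v$ is the sum over the $Y$-smooth $n\in E_v$. Both $C_v$ and the $C_{v,p}$ are $\mathcal F_Y$-measurable. Put $R_v=(\sum_{p>Y}|C_{v,p}|^2)^{1/2}$.

\begin{lemma}\label{L:variance}
With probability $1-o(1)$, some $v\in\mathcal V$ satisfies $R_v\ge e^{v/2}N^{\sqrt2-1-2\varepsilon}$.
\end{lemma}

\begin{proof}
Consider
\[ W_v=e^{-\sigma v}\sum_{p>Y}C_{v,p}\,p^{s_v-1}\log p=\sum_lw_lf(l),\qquad w_l=e^{-\sigma v}\sum_{\substack{p>Y\\lp\in E_v}}p^{s_v-1}\log p. \]
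Only primes $p\le e^{v+\delta}$ occur, so Cauchy--Schwarz gives $|W_v|\ll NR_v$. We compare $W_v$ with $\kappa_vF_Y(s_v)$, where
\[ \kappa_v=e^{-\sigma v}\int_{E_v}u^{s_v-1}du\ll e^{v/2}. \]
If $l\le e^{2N/5}$, then the condition $p>Y$ is automatic. The prime number theorem with its classical error term, and partial summation on each interval of $E_v$, give
\[ w_l=\kappa_vl^{-s_v}+O\bigl(e^{v/2}l^{-1/2}e^{-c\sqrt N}\bigr) \]
for some absolute $c>0$. For larger $l$ we use Chebyshev's bound $w_l\ll e^{v/2}l^{-1/2-\sigma}$. By orthogonality,
\[ \E|W_v-\kappa_vF_Y(s_v)|^2\ll e^v\Bigl(Ne^{-2c\sqrt N}+\sum_{l>e^{2N/5}}l^{-1-2\sigma}\Bigr)\ll e^vN^{-3}. \]
So, with probability $1-O(1/N)$, we have $|W_v-\kappa_vF_Y(s_v)|\le e^{v/2}$ for all $v\in\mathcal V$.

It remains to bound $\kappa_v$ from below. Substitute $u=e^{v+h}$, and note that $2\pi vh=\pi(v+h)^2-\pi v^2-\pi h^2$. Apart from endpoints, $u$ lies in $E_v$ exactly when $0<h\le\delta$ and $\sin\pi(v+h)^2>0$. Hence
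\[ e^{-v/2}|\kappa_v|=\Bigl|\int_0^\delta\mathbf 1_{\sin\pi(v+h)^2>0}\,e^{i\pi(v+h)^2}dh\Bigr|+O(\delta^2). \]
The imaginary part of the integral is $\delta/\pi+o(1)$. We can therefore fix $\delta$ so that $|\kappa_v|\gg e^{v/2}$, and the lemma follows from Lemma \ref{L:peak}.
\end{proof}

\subsection{Completing the proof of Theorem \ref{T:2}}

\begin{proof}[Proof of Theorem \ref{T:2}]
By \eqref{eq:linear}, the second moment of $|\Sigma_v|$ given $\mathcal F_Y$ is $|C_v|^2+R_v^2$, and its fourth moment is at most twice the square of this. The Paley--Zygmund inequality gives
\[ \p\bigl(|\Sigma_v|\ge R_v/2\mid\mathcal F_Y\bigr)\ge1/8. \]
Let $\mathcal E_N$ be the event that $|\Sigma_v|\ge\frac12e^{v/2}N^{\sqrt2-1-2\varepsilon}$ for some $v\in\mathcal V$. By Lemma \ref{L:variance}, we have $\p(\mathcal E_N\mid\mathcal F_Y)\ge1/8$ with probability $1-o(1)$.

Fix $M$, and put $\mathcal E=\bigcup_{N\ge M}\mathcal E_N$. As $N\to\infty$, L\'evy's zero--one law shows that $\p(\mathcal E\mid\mathcal F_Y)\to\mathbf 1_{\mathcal E}$ almost surely. By the previous paragraph, the limit is almost surely at least $1/8$. Thus $\p(\mathcal E)=1$ for every $M$, and almost surely infinitely many $\mathcal E_N$ occur. Now $\Sigma_v$ is the difference of the partial sums over $\mathcal A$ at $e^{v+\delta}$ and at $e^v$. This proves the theorem with $3\varepsilon$ in place of $\varepsilon$.
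\end{proof}

\section{Dirichlet polynomials and character sums}

We keep the notation $k=\lceil q\rceil\ge2$. Extend $f$ to the positive rationals by $f(u/w)=f(u)\overline{f(w)}$, and define the \emph{degree} of a reduced fraction by $\deg(u/w)=\Omega(uw)$. Let $\mathcal P$ be a finite set of primes. The $f(\rho)$, with $\rho$ a fraction composed of these primes, are the characters of the torus with coordinates $(f(p))_{p\in\mathcal P}$. By a \emph{multiplier} we mean an operator that is diagonal in this basis. By Fubini's theorem, its norm on $L^s$ does not increase when it acts on functions that also depend on other primes.

\subsection{An operator with polynomial range}
Let $\Lambda$ be the multiplier given by $\Lambda f(\rho)=(\deg\rho)f(\rho)$. For $t>0$, the operator $e^{-t\Lambda}$ is convolution with a product of Poisson kernels. These operators form a symmetric Markov semigroup.

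\begin{ha}\label{HA:poisson}
For any finite set $\mathcal P$ of primes, the following hold.
\begin{enumerate}
\item[(i)] \textup{(Stein \cite[Chapter III, Theorem 1]{Stein}.)} For complex $t$ with $|\arg t|<\pi/(2k)$, the operator $e^{-t\Lambda}$ is a contraction on $L^{2k}$.
\item[(ii)] \textup{(Weissler \cite{Weissler}.)} For real $t$ with $e^{2t}\ge2k-1$, it is a contraction from $L^2$ to $L^{2k}$.
\end{enumerate}
\end{ha}

Weissler's theorem is stated for one circle. It extends to a product of circles by Minkowski's inequality.

\begin{lemma}\label{L:kernel}
There is a constant $C=C(k)$ with the following property. For every finite set $\mathcal P$ of primes and every integer $d\ge2$, there is a multiplier $K$ such that
\begin{enumerate}
\item[(a)] $Kf(n)=f(n)$ for integers $n$ with $\Omega(n)\le d$;
\item[(b)] $Kf(\rho)=0$ whenever $\deg\rho>d^C$;
\item[(c)] $K$ has norm at most $1+O_k(1/d)$ on both $L^2$ and $L^{2k}$.
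\end{enumerate}
\end{lemma}

\begin{proof}
Put $\alpha=\pi/(8k)$, and let $\mathcal S$ be the sector $|\arg z|\le\pi/2-\alpha$. If $\arg z=\pm(\pi/2-\alpha)$, then
\[ (\Lambda-z)^{-1}=\int e^{tz}e^{-t\Lambda}\,dt, \]
where the integral is along the ray $\arg t=\pm2\alpha$. On this ray $|e^{tz}|=e^{-|tz|\sin\alpha}$. By Harmonic Analysis Result \ref{HA:poisson}(i), the resolvent has norm $O(1/|z|)$ on $L^{2k}$.

Fix $\gamma\in(1,2)$ with $\gamma(\pi/2-\alpha)<\pi/2$, and define
\[ M(z)=\exp\bigl(-z/d^3-(z/d^4)^\gamma\bigr),\qquad\psi(z)=M(z)-e^{-z/d^3}. \]
In $\mathcal S$ we have $\Re z^\gamma\ge0$, and so $|\psi(z)|\le(|z|/d^4)^\gamma e^{-|z|(\sin\alpha)/d^3}$. Cauchy's formula on $\partial\mathcal S$ represents $\psi(j)$ for every integer $j\ge0$, including $\psi(0)=0$. It follows that the norm of $\psi(\Lambda)$ on $L^{2k}$ is
\[ \ll\int_{\partial\mathcal S}|\psi(z)|\frac{|dz|}{|z|}\ll d^{-\gamma}. \]
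As $e^{-\Lambda/d^3}$ is a contraction, $M(\Lambda)$ has norm at most $1+O(1/d)$ on $L^{2k}$.

Because $\gamma>1$, we can choose $C\ge1$ so that $M(j)\le d^{-1}(2k)^{-j}$ for all $j>d^C$. By Parseval's identity and Harmonic Analysis Result \ref{HA:poisson}(ii), the part of $M(\Lambda)$ in degrees above $d^C$ has norm at most $1/d$ from $L^2$ to $L^{2k}$, and hence on $L^{2k}$. Let $K'$ be $M(\Lambda)$ with this part removed. It satisfies (b) and (c), the bound on $L^2$ being clear from $0<M(j)\le1$.

Finally, let $\Pi_j$ be the projection onto the $f(u/w)$ with $\Omega(u)-\Omega(w)=j$. It is obtained by multiplying every $f(p)$ by $e^{i\theta}$ and averaging against $e^{-ij\theta}$, so it is a contraction on every $L^s$. Since $M(j)^{-1}-1\ll d^{-2}$ for $j\le d$, the multiplier
\[ K=\Bigl(I+\sum_{j=1}^d\bigl(M(j)^{-1}-1\bigr)\Pi_j\Bigr)K' \]
has all three properties.
\end{proof}

\subsection{Comparison with the random model}
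Given $x\ge2$ and $j\ge1$, let $\mathcal Q_j$ be the set of primes with $x^{2^{-j}}<p\le x^{2^{1-j}}$. Let $\Omega_j(n)$ count the prime factors of $n$ in $\mathcal Q_j$, with multiplicity, and put $\Omega_{\le J}=\Omega_1+\dots+\Omega_J$. The next result places no condition on the size of the coefficients.

\begin{proposition}\label{P:transfer}
There is a constant $J_1=J_1(k,\varepsilon)$ with the following property. Let $J\ge J_1$, and let $b_n$ be complex numbers which vanish unless $\Omega_j(n)\le j^2$ for all $j>J$. If $I$ is an interval of length $T\ge x^{k+\varepsilon}$, then uniformly in $J$,
\[ \frac1T\int_I\Bigl|\sum_{n\le x}b_nn^{-it}\Bigr|^{2q}dt\ll\E\Bigl|\sum_{n\le x}b_nk^{\Omega_{\le J}(n)/2}f(n)\Bigr|^{2q}. \]
The same bound holds for $\varphi(r)^{-1}\sum_{\chi\bmod r}|\sum_{n\le x}b_n\chi(n)|^{2q}$, provided that $r\ge x^{k+\varepsilon}$ and that $b_n=0$ whenever $(n,r)>1$.
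\end{proposition}

\begin{proof}
For the primes in $\mathcal Q_1\cup\dots\cup\mathcal Q_J$, define a multiplier $K_0$ as follows. It multiplies $f(\rho)$ by $k^{-\Omega(\rho)/2}$ if $\rho$ is an integer not exceeding $x$, and by zero otherwise. By \eqref{eq:even} it is a contraction from $L^2$ to $L^{2k}$, and hence on each of these spaces. For each non-empty $\mathcal Q_j$ with $j>J$, let $K_j$ be the multiplier of Lemma \ref{L:kernel} with $\mathcal P=\mathcal Q_j$ and $d=j^2$. The product $K=K_0\prod_{j>J}K_j$ acts on functions $G$ of $(f(p))_{p\le x}$. Since $\sum j^{-2}$ converges, it has norm $O(1)$ on both $L^2$ and $L^{2k}$.

For any such $G$, we have a finite expansion $KG=\sum_\rho c_\rho f(\rho)$. Every $\rho$ that occurs has the form $mu/w$, with $m\le x$ and $uw\le x^\eta$, where
\[ \eta=\sum_{j>J}j^{2C}2^{1-j}. \]
We choose $J_1\ge1$ so that $\eta\le\varepsilon/(2k)$. The fractions that occur in $KG$ and in $(KG)^k$ then have numerator at most $x^{k+\varepsilon/2}$ and denominator at most $x^{\varepsilon/2}$. Cross-multiplying two distinct such fractions gives distinct positive integers of size at most $x^{k+\varepsilon}$. Their logarithms therefore differ by at least $1/T$.

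Put $\mathcal UG(t)=\sum_\rho c_\rho\rho^{-it}$. The mean value theorem of Montgomery and Vaughan \cite{MVHilbert}, applied to $\mathcal UG$ and to its $k$-th power, gives
\[ \frac1T\int_I|\mathcal UG(t)|^s\,dt\ll\E|KG|^s\ll\E|G|^s\qquad\text{for }s=2\text{ and }s=2k. \]
The linear map $\mathcal U$ is defined on the whole of $L^2$. By the Riesz--Thorin theorem, the left side is also $\ll\E|G|^s$ for $s=2q$. Now take $G=\sum_{n\le x}b_nk^{\Omega_{\le J}(n)/2}f(n)$. By Lemma \ref{L:kernel}(a) we have $\mathcal UG(t)=\sum_{n\le x}b_nn^{-it}$, as required.

For characters, discard the primes dividing $r$ and put $\mathcal UG(\chi)=\sum_\rho c_\rho\chi(\rho)$. The distinct fractions above are distinct modulo $r$, so orthogonality of characters replaces the mean value theorem.
\end{proof}

\subsection{Completing the proofs of Theorems \ref{T:3} and \ref{T:4}}

\begin{proof}[Proof of Theorem \ref{T:3}]
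By \eqref{eq:maximal} and the rapid decay of $\phi$, it suffices to prove the first bound without the maximum, for every interval $I$ of length $T$.

Put $p_0=(2\sqrt k)^{10}$. We may assume that $(a_n)$ is supported on $p_0$-rough integers. Indeed, we can group the terms according to the $p_0$-smooth part $n_0$ of $n$, and apply that special case with length $x/n_0$ (it is trivial if $x/n_0<2$). The general case then follows from Minkowski's inequality, because $\sum n_0^{-1/2}\ll1$.

For $n\le x$, let $J(n)$ be the least $J\ge J_1$ such that $\Omega_j(n)\le j^2$ for all $j>J$. If $J(n)=J>J_1$, then $\Omega_J(n)>J^2$. So for every $J\ge J_1$,
\[ |a_n|k^{\Omega_{\le J}(n)/2}\mathbf 1_{J(n)=J}\ll2^{-J^2}g_J(n), \]
where $g_J$ is completely multiplicative, with $g_J(p)=2\sqrt k$ for $p>\max(p_0,x^{2^{-J}})$ and $g_J(p)=1$ otherwise. This function satisfies the hypothesis of Proposition \ref{P:moment} with $B=2\sqrt k$, and Mertens' estimate gives $\Gamma(g_J)\ll2^{4kJ}$. We split the sum according to the value of $J(n)$, and apply Propositions \ref{P:transfer} and \ref{P:moment} to each part. This gives
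\[ \Bigl(\frac1T\int_I\Bigl|\sum_{n\le x}a_nn^{-it}\Bigr|^{2q}dt\Bigr)^{1/2q}\ll\sqrt x\,(\log x)^\beta\sum_{J\ge J_1}2^{4kqJ-J^2}\ll\sqrt x\,(\log x)^\beta. \]
The proof for characters is the same, after setting $a_n=0$ whenever $(n,r)>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:4}]
We may assume that $T^{1/2-\varepsilon}\ge16$. Apply Theorem \ref{T:3} with $q=\sqrt2$ and with each length $\min(e^j,T^{1/2-\varepsilon})$, for $j\ge3$. This gives the analogue of \eqref{eq:BC} for $t$ uniform on $[T,2T]$, with the maximum restricted to $u\le T^{1/2-\varepsilon}$. Summing over $j$, and adjusting $\lambda$ by a constant factor, proves the first assertion.

For the second, take $a_n=\mathbf 1_{\mathcal A}(n)$, and fix $\lambda$, an exponent $\theta<\sqrt2-1$, and $\eta>0$. By Theorem \ref{T:2}, there is an $X$ for which the event
\[ |S_a(x)|\le\lambda\sqrt x\,(\log x)^\theta(\log_2x)^{\sqrt2/4+\varepsilon}\qquad\text{for all }16\le x\le X \]
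has probability less than $\eta$. This event is a closed subset of the torus with coordinates $(f(p))_{p\le X}$. By the Kronecker--Weyl theorem, the point $(p^{-it})_{p\le X}$ becomes equidistributed on this torus as $T\to\infty$. So for all large $T$, it lies in that subset for a proportion less than $\eta$ of $t\in[T,2T]$. Since $\eta$ is arbitrary, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADH} L.-P. Arguin, G. Dubach and L. Hartung, \emph{Maxima of a random model of the Riemann zeta function over intervals of varying length}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{60} (2024).

\bibitem{AOR} L.-P. Arguin, F. Ouimet and M. Radziwi\l\l, \emph{Moments of the Riemann zeta function on short intervals of the critical line}, Ann. Probab. \textbf{49} (2021).

\bibitem{AHZ} M. Aymone, W. Heap and J. Zhao, \emph{Partial sums of random multiplicative functions and extreme values of a model for the Riemann zeta function}, J. Lond. Math. Soc. \textbf{103} (2021).

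\bibitem{BCL} K. Ball, E. A. Carlen and E. H. Lieb, \emph{Sharp uniform convexity and smoothness inequalities for trace norms}, Invent. Math. \textbf{115} (1994), 463--482.

\bibitem{BRW} A. Ben-Aroya, O. Regev and R. de Wolf, \emph{A hypercontractive inequality for matrix-valued functions with applications to quantum computing and LDCs}, Proc. 49th IEEE FOCS, 2008.

\bibitem{Bhatia} R. Bhatia, \emph{Matrix Analysis}, Springer, 1997.

\bibitem{Caich} R. Caich, \emph{Almost sure upper bound for random multiplicative functions}, arXiv:2304.00943.

\bibitem{Chen} B. Chen, X. Fang, F. Guo, S. Hou, Y. Shao and Q. Zhou, \emph{The local embedding problem for Hardy spaces of Dirichlet series}, arXiv:2609.11560.

\bibitem{DWZZ} Z. Dong, W. Wang, H. Zhang and S. Zhao, \emph{High moments of character sums and zeta sums with multiplicative weights}, arXiv:2612.04883.

\bibitem{DPC} B. Durkan and A. Pearce-Crump, \emph{A sharp almost sure upper bound for partial sums of random multiplicative functions}, arXiv:2607.29429.

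\bibitem{Grafakos} L. Grafakos, \emph{Modern Fourier Analysis}, 3rd ed., Springer, 2014.

\bibitem{Hardy} S. Hardy, \emph{Almost sure bounds for a weighted Steinhaus random multiplicative function}, arXiv:2307.00499.

\bibitem{HarperZeta} A. J. Harper, \emph{Sharp conditional bounds for moments of the Riemann zeta function}, arXiv:1305.4618.

\bibitem{HarperHigh} A. J. Harper, \emph{Moments of random multiplicative functions, II: High moments}, Algebra Number Theory \textbf{13} (2019), 2277--2321.

\bibitem{HarperFluct} A. J. Harper, \emph{Almost sure large fluctuations of random multiplicative functions}, Int. Math. Res. Not. (2023); arXiv:2012.15809.

\bibitem{HRS} W. Heap, M. Radziwi\l\l\ and K. Soundararajan, \emph{Sharp upper bounds for fractional moments of the Riemann zeta function}, Q. J. Math. \textbf{70} (2019).

\bibitem{KSX} O. Klurman, I. D. Shkredov and M. W. Xu, \emph{On the random Chowla conjecture}, Geom. Funct. Anal. \textbf{33} (2023).

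\bibitem{LTW} Y.-K. Lau, G. Tenenbaum and J. Wu, \emph{On mean values of random multiplicative functions}, Proc. Amer. Math. Soc. \textbf{141} (2013), 409--420.

\bibitem{TwoFour} \emph{Moments of orders 2 to 4 for character sums and zeta sums}, preprint, arXiv:2612.12677.

\bibitem{Ten} H. L. Montgomery, \emph{Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis}, Amer. Math. Soc., 1994.

\bibitem{MVHilbert} H. L. Montgomery and R. C. Vaughan, \emph{Hilbert's inequality}, J. Lond. Math. Soc. (2) \textbf{8} (1974), 73--82.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Multiplicative Number Theory I: Classical Theory}, Cambridge University Press, 2007.

\bibitem{PisierK} G. Pisier, \emph{Holomorphic semi-groups and the geometry of Banach spaces}, Ann. of Math. \textbf{115} (1982), 375--392.

\bibitem{Pisier} G. Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, in Probability and Analysis (Varenna, 1985), Lecture Notes in Math. 1206, Springer, 1986, 167--241.

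\bibitem{Shala} B. Shala, \emph{Large fluctuations of sums of a random multiplicative function}, arXiv:2602.20086.

\bibitem{Stein} E. M. Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Princeton University Press, 1970.

\bibitem{Szabo} B. Szab\'o, \emph{High moments of theta functions and character sums}, Mathematika \textbf{70} (2024).

\bibitem{Verreault} W. Verreault, \emph{Almost sure upper bound for sums of random multiplicative functions and critical chaos}, arXiv:2608.21354.

\bibitem{Weissler} F. B. Weissler, \emph{Logarithmic Sobolev inequalities and hypercontractive estimates on the circle}, J. Funct. Anal. \textbf{37} (1980), 218--234.

\end{thebibliography}
\end{document}
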